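# Anomalous exponents of large order in two models of passive scalar advection: Saturation and its breakdown

Claude

*Autonomous unpublished manuscript*

## Abstract

High-order statistics are studied for a tracer and a density advected by a Gaussian, white-in-time velocity field with scaling exponent $0<\varepsilon<2$. The space dimension $d\ge2$, the compressibility and the anisotropy of the forcing are arbitrary. Bounds on the anomalous exponents are proved without any small parameter, uniformly in the diffusivity. For $\varepsilon>1$, the exponents $\zeta_n$ of the tracer structure functions stay bounded as $n\to\infty$, which establishes the conjectured saturation. For $\varepsilon\le1$, saturation fails. If $\varepsilon<1$, then $\zeta_n$ lies between two constant multiples of $(\ln n)^{1-\varepsilon}$. If $\varepsilon=1$, it diverges no faster than $(\ln\ln n)^2$. In a compressible flow, the same laws hold for the moments of the mass contained in a small ball.

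## I. Introduction

Kraichnan's model [1] is the standard example in which turbulent intermittency can be calculated from the equations of motion; see the review [2]. Its anomalous exponents were found to first order in the velocity exponent $\varepsilon$ [3] and in $1/d$ [4], and later to order $\varepsilon^3$ [5]. Compressible flows were treated in Ref. [6]. Antonov and Honkonen [7] combined compressibility with large-scale anisotropy, for both a tracer and a density. They found the pair exponents exactly and the higher ones to order $\varepsilon^2$.

These expansions hold at fixed order $n$ and do not describe the strongest fluctuations, $n\to\infty$. Instanton arguments [8,9] predict that the exponents $\zeta_n$ tend to a constant. Simulations support this for fairly smooth velocities, and saturation has been expected for every $\varepsilon$ [10]. On the other hand, a many-body approximation gives $\zeta_n\propto\ln n$ [11], and a large-order study of the $\varepsilon$ expansion was inconclusive [12].

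Rigorous work on the model has mostly concerned second moments [13,14]. A sharp higher-moment threshold is known for rough initial data [15], but it comes from the initial time layer and does not apply to the forced problem. Anomalous exponents have been established for a different model, with a time-independent velocity, when its scaling exponent is small and the order is limited [16]. We know of no earlier proof of anomalous scaling for the forced incompressible Kraichnan model at any fixed $\varepsilon$.

In this paper we prove that the exponents saturate if and only if $\varepsilon>1$, and we find their order of growth for $\varepsilon<1$. The threshold has a simple origin. Eddies of size $\ell$ separate particles at the speed $\ell^{\varepsilon-1}$, and the fastest of $n$ particles in a cloud of size $r$ exploits eddies down to $\ell\sim r/\ln n$. Small eddies give it an unlimited advantage only when $\varepsilon\le1$.

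Section II gives the models and the results. The spreading of a many-particle cloud is estimated in Sec. III and used in Sec. IV to bound the moments from below. The overlap of two clouds is estimated in Sec. V and used in Sec. VI to bound them from above. Section VII discusses the results.

## II. Large-order exponents for passive tracer and density

The tracer and the density obey, respectively, the Stratonovich equations

$$\partial_t\theta+v_i\partial_i\theta=\nu_0\partial^2\theta+f,\qquad \theta|_{t=0}=0,\tag{1}$$

$$\partial_t\theta+\partial_i(v_i\theta)=\nu_0\partial^2\theta,\qquad \theta|_{t=0}=1,\tag{2}$$

in $\mathbb R^d$, with $d\ge2$ and $\nu_0>0$. The fields $f$ and $v$ are independent, centered and Gaussian, with covariances $\delta(t-t')\,\mathcal C(x-x')$ and $\delta(t-t')K_{ij}(x-x')$. The function $\mathcal C$ is continuous and nonconstant, and may be anisotropic. As in Ref. [7],

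$$K_{ij}(x)=\int\frac{dk}{(2\pi)^d}\,\frac{D_0(\delta_{ij}-k_ik_j/k^2)+D_0'\,k_ik_j/k^2}{(k^2+m^2)^{(d+\varepsilon)/2}}\,e^{ik\cdot x}.\tag{3}$$

The compressibility is $\alpha=D_0'/D_0\in[0,\infty]$. We choose units with $m=D_0+D_0'=1$, and put $\gamma=2-\varepsilon$. The dissipation length is $\eta=\nu_0^{1/\varepsilon}$.

Fix a time $0<T<\infty$ and an even order $n$. For the models (1) and (2), respectively, define

$$S_n(r)=\sup_{|x-y|\le r}\mathrm E\,[\theta(T,x)-\theta(T,y)]^n,\qquad M_n(r)=\mathrm E\Big[\int_{|x|\le r}\theta(T,x)\,dx\Big]^n.$$

Set

$$\lambda_n=\begin{cases}(\ln n)^{1-\varepsilon},&\varepsilon<1,\\ (\ln\ln n)^2,&\varepsilon=1,\\ 1,&\varepsilon>1.\end{cases}$$

Throughout, $n$ is sufficiently large. Positive constants $c,C$ never depend on $r$ or $\nu_0$, and depend on $n$ only when so marked. Those occurring in exponents depend only on $d,\varepsilon,\alpha$. Our main result has two parts.

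*For $0<\varepsilon<2$ and $C\eta\ln n\le r\le c$,*

$$S_n(r)\ge c_n r^{C\lambda_n},\qquad\text{and, if }\alpha>0,\qquad M_n(r)\ge c_n r^{C\lambda_n}.\tag{4}$$

*For $0<\varepsilon\le1$ there are numbers $p_n\to\infty$, with $p_n\ge c(\ln n)^{1-\varepsilon}$, such that for $C_n\eta\le r\le c_n$,*

$$S_n(r)\le C_n r^{p_n},\qquad M_n(r)\le C_n r^{p_n}.\tag{5}$$

No power law is assumed. Let $\zeta_n$ be any limit point of $\ln S_n/\ln r$ as first $\nu_0\to0$ and then $r\to0$. Equations (4) and (5) give

$$\begin{aligned}
&c(\ln n)^{1-\varepsilon}\le\zeta_n\le C(\ln n)^{1-\varepsilon}&&\text{for }0<\varepsilon<1,\\
&\zeta_n\to\infty,\quad \zeta_n\le C(\ln\ln n)^2&&\text{for }\varepsilon=1,\\
&\zeta_n\le C&&\text{for }1<\varepsilon<2.
\end{aligned}\tag{6}$$

For $\alpha>0$ the same holds for the exponent of $M_n$. In the renormalization-group description of Ref. [7], these two exponents are $\zeta_{n0}$ and $nd+n(1-\varepsilon/2)+\Delta_n$.

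The tracer bounds extend to the steady state $T=\infty$. For (4) this is immediate, since $S_n$ increases with $T$. For (5) we need $S_n(1)$ to remain bounded as $\nu_0\to0$. This is verified in Sec. VI for $d\ge3$ and rapidly decaying $\mathcal C$.

We use the standard Lagrangian representation [2,17]. For given $v$, let $P_t(x,dy)$ be the law at time $t$ of a diffusing particle released at $x$. These kernels compose over successive time intervals and are independent over disjoint ones. Their statistics are stationary, homogeneous and isotropic. Particles that are independent given $v$ become, after averaging over $v$, martingales with covariations

$$d[X^i_a,X^j_b]=\{K_{ab}(X^i-X^j)+2\nu_0\delta_{ij}\delta_{ab}\}\,dt.$$

This nondegenerate martingale problem is well posed. Hence every martingale in its filtration is an integral with respect to a finite-dimensional Brownian motion, and this remains true after a Girsanov change of measure [18].

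The separation $R_t$ of two particles has the generator $\mathcal M=(S_{ab}+2\nu_0\delta_{ab})\partial_a\partial_b$, where $S(x)=K(0)-K(x)$. Equation (3) gives the matrix inequalities

$$c\min(|x|,1)^\varepsilon\le S(x)\le C\min(|x|,1)^\varepsilon.\tag{7}$$

Write $\|Z\|_p=(\mathrm E|Z|^p)^{1/p}$. For $p\ge2$, the Burkholder–Davis–Gundy inequality bounds $z=\|\sup_{s\le t}|R_s-R_0|\|_p$ by $C[pt(|R_0|^\varepsilon+z^\varepsilon+\nu_0)]^{1/2}$. Therefore

$$\|R_t-R_0\|_p\le C[pt(|R_0|^\varepsilon+\nu_0)]^{1/2}+C(pt)^{1/\gamma}.\tag{8}$$

The solution of (2) is $\int dx\,P_T(x,\cdot)$. The solution of (1) is the integral of $f$ along backward trajectories, which have the same statistics as forward ones. For a signed measure $\mu$, put $|\mu|_{\mathcal C}^2=\iint\mathcal C(y-y')\mu(dy)\mu(dy')$ and

$$\mathcal N_T(\mu)=\Big\|\Big(\int_0^T|\mu P_s|_{\mathcal C}^2\,ds\Big)^{1/2}\Big\|_n .$$

Averaging over $f$ gives

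$$S_n(r)=(n-1)!!\,\sigma(r)^n,\qquad \sigma(r)=\sup_{|x-y|\le r}\mathcal N_T(\delta_x-\delta_y).\tag{9}$$

The functional $\mathcal N_T$ is a translation-invariant seminorm that increases with $T$. Let $|\cdot|_1$ denote the total variation norm. Minkowski's inequality and independence in time yield

$$\mathcal N_T(\psi*\mu)\le|\psi|_1\,\mathcal N_T(\mu),\tag{10}$$

$$\|\mathcal N_T(\mu P_t)\|_n\le\mathcal N_{T+t}(\mu)\le C\sqrt t\,|\mu|_1+\|\mathcal N_T(\mu P_t)\|_n.\tag{11}$$

## III. Entropy analysis of many-particle dispersion

The quantity $\lambda_n$ comes from the following estimate.

*Let $X^0,\dots,X^q$, $q\ge16$, satisfy $dX^i=\sigma^i dW$ with bounded matrices $\sigma^i$, in a filtration all of whose martingales are integrals with respect to the Brownian motion $W$. Suppose that at all times*

$$|X^i-X^j|\le1,\qquad|\sigma^i-\sigma^j|^2\le|X^i-X^j|^\varepsilon+(\ln q)^{-\varepsilon}.$$

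*Then for $t\lambda_q\le1$ the displacements $\Delta X^i=X^i_t-X^i_0$ obey*

$$\mathrm E\max_i|\Delta X^i-\Delta X^0|\le C\sqrt{t\lambda_q}.\tag{12}$$

The proof measures, scale by scale, how fast the noise reveals the position of the extreme particle. It is a dynamical version of chaining with mutual information [19].

Fix a unit vector $e$, and let $I$ be the index that maximizes $e\cdot\Delta X^i$. Since $\mathrm E\Delta X^0=0$, it suffices to bound $\mathrm E\,e\cdot\Delta X^I$ and sum over the $2d$ coordinate directions. Let $p^i_s$ be the probability that $I=i$, given the past up to time $s$. These are martingales, so $dp^i=p^ih^i\cdot dW$ with $\sum_i p^ih^i=0$. Itô's formula for $\sum p^i\ln p^i$ and for $p^iX^i$ gives

$$\mathrm E\int_0^t|h^I|^2ds\le2\ln(q+1),\qquad \mathrm E\,\Delta X^I=\mathrm E\int_0^t\sigma^Ih^I\,ds.\tag{13}$$

Let $k_*$ be the largest integer with $2^{k_*}\le\ln q$. At each time $s$ introduce the blurred positions

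$$Y_k=X^I_s+\sum_{j=k}^{k_*}2^{-j}Z_j,\qquad0\le k\le k_*,$$

where the $Z_j$ are independent auxiliary vectors with density proportional to $\exp(-\sqrt{1+z^2})$. Let $Y_{-1}$ be constant and $Y_{k_*+1}=I$. Denote by $\langle\cdot\rangle_k$ the average over $I$ given $Y_k$ and the past. Given the past, the $Y_k$ form a Markov chain, so these averages form a martingale in $k$. Comparing $I$ with a conditionally independent copy gives

$$\mathrm E|\sigma^I-\langle\sigma\rangle_k|^2\le C2^{-k\varepsilon},\qquad-1\le k\le k_*.\tag{14}$$

Define

$$A_k^2=\mathrm E\int_0^t|\langle h\rangle_k|^2ds,\qquad \Sigma=\sum_{k=-1}^{k_*}(t\,2^{-k\varepsilon})^{1/2}A_{k+1}.$$

Expand $\sigma^I-\langle\sigma\rangle_k$ into the differences $\langle\sigma\rangle_{j+1}-\langle\sigma\rangle_j$, $j\ge k$. When the $j$th difference is averaged against $h$, we may replace $h$ by $\langle h\rangle_{j+1}$. The Schwarz inequality and (14) then give

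$$\mathrm E\int_0^t\big|\big\langle(\sigma-\langle\sigma\rangle_k)\,h\big\rangle_k\big|\,ds\le C\Sigma.\tag{15}$$

Since $\langle h\rangle_{-1}=0$, the case $k=-1$ shows that $|\mathrm E\Delta X^I|\le C\Sigma$.

To bound $A_k$ for $0\le k\le k_*$, consider the conditional density of $Y_k$, which has the form $\rho(y)=\sum_ip^i\phi(y-X^i)$. Its entropy $H=-\int\rho\ln\rho$ is at least that of $2^{-k}Z_k$, and $\rho$ has bounded variance. Thus $-C(k+1)\le H\le C$. The vectors $g^i=\nabla\ln\phi(y-X^i)$ satisfy $|g^i|\le2^k$.

The Itô drift of $H$ is $\frac12\sum\ddot H$, summed over the components of $W$. For one component, $h^i$ is a number and $\sigma^i$ a vector, and the dots are derivatives at $u=0$ along $p^i(1+uh^i)$, $X^i+u\sigma^i$. Omitting the index $k$, we have

$$\dot\rho=\rho\langle h-g\cdot\sigma\rangle,\qquad\ddot\rho=\nabla\cdot\big[\rho\langle\sigma(g\cdot\sigma-2h)\rangle\big],\qquad\nabla\rho=\rho\langle g\rangle,$$

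and therefore

$$\ddot H=\int\rho\,\big\{\langle g\rangle\cdot\langle\sigma(g\cdot\sigma-2h)\rangle-\langle h-g\cdot\sigma\rangle^2\big\}.$$

Put $w(y)=\langle\sigma\rangle$ and $\sigma'=\sigma-w$, so that $\partial_bw_a=\langle\sigma_a'g_b\rangle$. The terms containing undifferentiated $w$ add up to

$$\int\nabla\rho\cdot[(w\cdot\nabla)w-w\,\nabla\!\cdot w]=-\int\rho\,[\partial_aw_b\,\partial_bw_a-(\nabla\!\cdot w)^2].$$

The common sweeping velocity thus drops out:

$$\ddot H=\int\rho\,\big\{-\langle h\rangle^2+2\langle h\rangle\nabla\!\cdot w-2\langle g\rangle\cdot\langle\sigma'h\rangle+\langle g\rangle\cdot\langle\sigma'(g\cdot\sigma')\rangle-\partial_aw_b\,\partial_bw_a\big\}.$$

Sum over the components, integrate in time and average. Bound the second term by $\frac12\langle h\rangle^2+2(\nabla\!\cdot w)^2$, the third by (15), and the terms quadratic in $\sigma'$ by (14). The result is

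$$A_k^2\le C\,(k+1+2^k\Sigma+t\,2^{k\gamma})\le C2^k(1+\Sigma),$$

because $t\,2^{k(1-\varepsilon)}\le t\lambda_q\le1$. By (13), the final bound also holds for $k=k_*+1$, and $\Sigma$ is finite. Hence

$$\Sigma\le C\sqrt{t(1+\Sigma)}\sum_{k=-1}^{k_*}2^{k(1-\varepsilon)/2}\le C\sqrt{t\lambda_q(1+\Sigma)}.$$

This gives $\Sigma\le C\sqrt{t\lambda_q}$ and proves (12).

## IV. Lower bounds for structure functions and density moments

We first show that two clouds can be pulled apart almost intact with probability $e^{-C\lambda_n}$. The shift of the velocity field used for this is a counterpart of the instantons of Refs. [8,9].

Let $2\eta\ln n\le r\le1$, $q=n^3$, and $t=r^\gamma/(C_1\lambda_n)$ with $C_1$ large. Release a reference particle $X^0$ at the origin, $q$ particles in the ball $B(0,r/8)$, and $q$ particles in $B(re,r/8)$, where $|e|=1$. Let $\mathcal E$ be the event that at time $t$ the two groups lie, respectively, in

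$$B_0=B(X_t^0,3r/16),\qquad B_1=B(X_t^0+2re,3r/16).$$

We claim that, uniformly in the initial positions,

$$\Pr(\mathcal E)\ge e^{-C\lambda_n}.\tag{16}$$

Give the second group the additional drift $re/t$, and let $\tilde X^i$ be the positions with this drift subtracted. Stop when some $\tilde X^i-X^0$ has changed by $r/16$. Until then, the distances between the $\tilde X^i$ are comparable to those between the $X^i$. After rescaling lengths by $2r$ and time by a multiple of $r^\gamma$, the stopped martingales satisfy the hypotheses of (12). For large $C_1$, the event $\mathcal E$ therefore has probability at least $1/2$ under the modified law.

Until the stopping time, the added drifts are the values of a single field $u(y)=(r/t)\,u_0((y-y_s)/r)$, centered at $y_s=X^0_s+(1+s/t)re$. Here $u_0$ is smooth, equals $e$ on $B(0,1/4)$, and vanishes outside $B(0,1/2)$. We take it solenoidal if $D_0>0$ and potential otherwise. The Schwarz inequality in Fourier space gives, for any vectors $z^i$,

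$$\Big(\sum_iz^i\cdot u(X^i)\Big)^2\le C\,\frac{r^{\gamma}}{t^2}\sum_{ij}z^i\cdot K(X^i-X^j)z^j,$$

since $\int|\hat u|^2(k^2+1)^{(d+\varepsilon)/2}dk\le Cr^\gamma/t^2$. By Girsanov's theorem, the relative entropy of the modified law is at most $Cr^\gamma/t\le C\lambda_n$. The entropy inequality $\frac12\ln[1/\Pr(\mathcal E)]\le C\lambda_n+\ln2$ now proves (16).

The tracer involves differences of measures, so the small part of each cloud that escapes could cancel the signal. To control it, let $\mathcal D(r,e)$ consist of the differences $\mu_1-\mu_0$ of probability measures supported in $B(x+re,r/8)$ and $B(x,r/8)$, for some $x$. Define

$$s_T(r)=\sup_e\ \inf_{\mu\in\mathcal D(r,e)}\mathcal N_T(\mu),\qquad\bar s_T(r)=\sup_{r'\le r}s_T(r')\le\sigma(r).$$

This quantity controls smoothed gradients. To see this, choose a Schwartz function $\phi$ whose Fourier transform equals $1$ for $|k|\le1$ and vanishes for $|k|\ge2$. Put $\phi_R=R^{-d}\phi(\cdot/R)$ and $\Gamma(R)=\max_e\mathcal N_T(\partial_e\phi_R)$. Since $\partial_e^2\phi_R=\partial_e\phi_R*\partial_e\phi_{R/2}$, Eq. (10) gives $\mathcal N_T(\partial_e^2\phi_R)\le C\Gamma(R)/R$. For the maximizing $e$ and any $\mu\in\mathcal D(r,e)$, Taylor's formula then yields

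$$|\phi|_1\,\mathcal N_T(\mu)\ge\mathcal N_T(\phi_R*\mu)\ge(r-r/4-Cr^2/R)\,\Gamma(R).$$

Taking $r/R$ to be a small constant, we find

$$R\,\Gamma(R)\le C\bar s_T(R).\tag{17}$$

Let $\chi$ be a fixed smooth probability density, rescaled to be supported in $B(0,r/16)$. Its dyadic Fourier decomposition $\chi=\sum_{j\ge0}\chi_j$ satisfies $|\chi_j|_1\le C4^{-j}$ and $\chi_j=\chi_j*\phi_{r2^{-j-1}}$. Equations (10) and (17) give

$$\max_e\mathcal N_T(\partial_e\chi)\le C\bar s_T(r)/r.\tag{18}$$

Now take $\mu=\mu_1-\mu_0\in\mathcal D(r,e)$ with $x=0$, and draw the initial positions of the two groups independently from $\mu_0$ and $\mu_1$. Let $\beta_i$ be the mass of $\mu_iP_t$ outside $B_i$. Then

$$\Pr(\mathcal E)=\mathrm E\,(1-\beta_0)^q(1-\beta_1)^q\le\Pr(\beta_0+\beta_1\le n^{-2})+e^{-n}.$$

By (16), $\beta_0+\beta_1\le n^{-2}$ with probability at least $e^{-C\lambda_n}$.

The root-mean-square distance of $\mu_iP_t$ from the center of $B_i$ has $L^{2\lambda_n}$ norm at most $Cr$, by (8). It thus exceeds $C'r$ with probability at most $(C/C')^{2\lambda_n}$. For large $C'$, both of the following hold on an event of probability at least $e^{-C\lambda_n}$: the escaped mass is at most $n^{-2}$, and these distances are at most $C'r$.

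On this event, move the escaped mass to the centers of the balls. By the Schwarz inequality, the total of mass times distance moved is at most $Cr/n$. The modified measure, convolved with $\chi$, belongs to $\mathcal D(2r,e)$. Equations (10) and (18) therefore imply

$$\mathcal N_T(\mu P_t)\ge\mathcal N_T(\chi*\mu P_t)\ge\inf_{\mathcal D(2r,e)}\mathcal N_T-C\bar s_T(r)/n.$$

With (11), this gives

$$s_{T+t}(r)\ge e^{-C\lambda_n/n}\,[s_T(2r)-C\bar s_T(2r)/n].$$

Either $\bar s_T(2r)=\bar s_T(r)$, or $\bar s_T(2r)$ is the supremum of $s_T(2r')$ over $r/2<r'\le r$. In both cases, for $r\ge4\eta\ln n$,

$$\bar s_{T+r^\gamma}(r)\ge e^{-C\lambda_n/n}\,\bar s_T(2r).\tag{19}$$

To start the iteration, choose $r_0\le1/2$ so small that $\sum_j(2^{-j}r_0)^\gamma\le T/2$ and the spectral measure of $\mathcal C$ has mass in $0<|k|\le1/r_0$. Jensen's inequality gives

$$\mathcal N_{T/2}(\psi)^2\ge\int_0^{T/2}|\mathrm E\,\psi P_s|^2_{\mathcal C}\,ds,$$

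and $\mathrm EP_s$ is a heat kernel with bounded diffusivity. Applying this to $\psi=\partial_e\phi_{r_0}$ and using (17), we obtain $\bar s_{T/2}(r_0)\ge c$. Iteration of (19) yields

$$\sigma(r)\ge c\,r^{C\lambda_n/n},\tag{20}$$

which proves (4) for the tracer.

For the density, consider $n$ particles and put $D=\max_i|X^i-X^1|$. Let $\Phi(r,T)=\int dx_2\cdots dx_n\Pr(D_T\le r)$, where the $x_i$ are the initial positions and $x_1=0$. Homogeneity gives

$$cr^d\,\Phi(r/2,T)\le M_n(r)\le Cr^d\,\Phi(2r,T).\tag{21}$$

Suppose $\alpha>0$ and $D_0^{\rm cl}\le r$, where $D_0^{\rm cl}$ is the initial value of $D$. Repeat the proof of (16) with a potential field $u$, localized at scale $r$ and equal to $-(y-X^1)/t$ on $B(X^1,2r)$. The martingales are now $e^{s/t}(X_s^i-X_s^1)$, stopped when one of them has moved by $r/4$. Since $5/(4e)<1/2$, we obtain $\Pr(D_t\le r/2)\ge e^{-C\lambda_n}$.

The mean density equals $1$, so Jensen's inequality and (21) give $\Phi(r_0,T')\ge c_n$ at any time $T'$. Place the successive halvings at the end of the interval $[0,T]$. The Markov property then proves (4) for the density.

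## V. Coupling analysis of rough flows

In this section and the next, $\varepsilon\le1$. Define the overlap $o_t(x,y)=1-\frac12|P_t(x,\cdot)-P_t(y,\cdot)|_1$. For given $v$, it is the probability that two optimally coupled particles coincide. We shall prove the following.

*There are numbers $\omega_n\to\infty$, with $c(\ln n)^{1-\varepsilon}\le\omega_n\le\sqrt n$, such that for $C_n\eta\le r\le c_n$, $t=r^\gamma/\omega_n$ and $|x-y|\le r$,*

$$\Pr\big[o_t(x,y)<n^{-1/2}\big]\le e^{-c\omega_n},\tag{22}$$

$$\Pr\big[\sup_zP_t(x,B(z,r))>1-n^{-1/2}\big]\le e^{-c\omega_n}.\tag{23}$$

The proof has three steps. Nearby clouds overlap on average; particles can be steered by selection within their clouds; and steering brings two clouds into contact with high probability.

On radial functions, $\mathcal M=a_L\partial_r^2+(d-1)a_Tr^{-1}\partial_r$, where $a_L,a_T$ are the longitudinal and transverse eigenvalues of $S+2\nu_0$. Since $\gamma\ge1$, Eq. (7) gives $\mathcal Mr^\gamma\ge0$ for all $r>0$, and

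$$\mathcal Mr^\gamma\ge c\qquad(0<r\le1).\tag{24}$$

### A. Overlap of nearby clouds

Put $\Theta(r,t)=\sup_{|x-y|\le r}\mathrm E[1-o_t(x,y)]$, which is nonincreasing in $t$. We claim that, for some $a>0$,

$$\Theta(a\ell,\ell^\gamma)\le1/4\qquad(\eta\le\ell\le1).\tag{25}$$

The argument combines the two-point balance used for second moments in Ref. [14] with Nash's use of entropy [20].

Let $\chi$ be a fixed smooth radial probability density, rescaled to be supported in $B(0,\delta)$ with $\delta\le\ell$. Let $\vartheta$ solve the unforced tracer equation with initial value $\chi$. Since $\nu_0>0$, it has a square-integrable gradient, and Itô's formula applies to the integrals below [21]. To regularize them at $\vartheta=0$, add a positive constant to $\vartheta$, subtract the value of the integrand at infinity, and remove the constant in the final inequality.

By homogeneity, the densities of $P_t(0,\cdot)*\chi$ and $P_t(y,\cdot)*\chi$ at a point $z$ have the same joint law as $\vartheta_t(-z)$ and $\vartheta_t(y-z)$. For $t\le\ell^\gamma$, the first density has mean variance at most $C\ell^2$, by (8). Hence its mean entropy is at most $C+d\ln\ell$. In the mean entropy balance the velocity terms cancel for any $\alpha$, leaving

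$$\mathcal I\equiv\nu_0\int_0^t\!ds\ \mathrm E\!\int\frac{|\nabla\vartheta|^2}{\vartheta}=\int\chi\ln\chi-\mathrm E\!\int\vartheta_t\ln\vartheta_t\le C+d\ln\frac\ell\delta.$$

Let $F(u_1,u_2)=(u_1-u_2)^2/(u_1+u_2)$ and $G(s,y)=\mathrm E\int F(\vartheta_s(x),\vartheta_s(x+y))\,dx$. The function $G$ is radial, lies in $[0,2]$, and vanishes at $y=0$. Itô's formula and integration by parts give

$$\partial_sG=\mathcal MG-\nu_0\,\mathrm E\!\int\big[F_{11}|\nabla\vartheta(x)|^2+F_{22}|\nabla\vartheta(x+y)|^2\big]dx.$$

Here $F_{11}=8u_2^2/(u_1+u_2)^3\le8/u_1$, and similarly for $F_{22}$. Thus $\bar G=\int_0^tG\,ds$ satisfies $\mathcal M\bar G\le2+16\mathcal I$.

By (24), the function $w=\bar G-C(1+\mathcal I)r^\gamma$ has $\mathcal Mw<0$ on $(0,1]$. Therefore $w''<0$ wherever $w'\ge0$. Since $w(0)=0$ and $w'(0+)\le0$, it follows that $w\le0$.

Consequently, for $|y|\le r\le1$ there is a time $s\le t$ with $G(s,y)\le C(1+\mathcal I)r^\gamma/t$. The mean $L^1$ distance between the two smoothed kernels is at most $\sqrt{2G}$. Coupling them optimally couples the unsmoothed kernels to within $2\delta$, apart from the mismatched mass. By independence in time,

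$$\Theta(r,t+t')\le C\Big[\frac{r^\gamma}{t}\Big(1+\ln\frac\ell\delta\Big)\Big]^{1/2}+\Theta(2\delta,t').$$

Iterate with $r_k=a2^{-k}\ell$, $\delta=r_k/4$ and $t_k=(r_k\ell)^{\gamma/2}$. For small $a$, the times sum to at most $\ell^\gamma/2$ and the errors to at most $1/4$.

It remains to check that $\Theta(r,t')\to0$ as $r\to0$ at fixed $\nu_0,t'>0$. The operator $\mathcal M$ is uniformly elliptic with bounded Hölder coefficients, so $R_{t'}$ has a bounded density. Hence $P_{t'}(x,\cdot)$ has a square-integrable density and defines a bounded measurable function of $x$ with values in $L^1(\Pr\otimes\,dy)$. Such functions are continuous under translation in the local mean. By homogeneity, the norm of an increment depends only on the shift, so it tends to zero. This proves (25).

### B. Steering by selection

Call a speed $U>0$ *attainable with weight $b$* if the following holds whenever $\ell$ and $\eta/\ell$ are sufficiently small. There is a probability measure $\tilde P\le bP_{\ell^\gamma}(0,\cdot)$, depending only on the velocity during $[0,\ell^\gamma]$, such that $|\mathrm E\int y\,\tilde P(dy)|\ge U\ell$.

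By translating and rotating the rule, and mixing it with $P$, we can make the mean displacement exactly $U\ell e$, from any point and in any direction $e$. A walker that takes $j$ such steps has, for given $v$, a law bounded by $b^j$ times that of an ordinary particle.

*Some positive speed is attainable with weight $2$.* Draw two particles and keep the one that is ahead along $e$. The mean displacement along $e$ is $\frac12\mathrm E|e\cdot R_t|$, with $R_0=0$ and $t=\ell^\gamma$. Itô's formula for the convex function $|R|^\gamma$, together with (24) and (8), gives $\mathrm E|R_t|^\gamma\ge ct$. Also $\|R_t\|_4\le C\ell$. Hölder's inequality and isotropy then give $\mathrm E|e\cdot R_t|\ge c\ell$.

For the rest of this section we measure length in units of $\ell$ and time in steps. Compare each walker, during one step, with an ordinary particle released at the same point. Their joint law is at most $b$ times that of two ordinary particles. By (8), the change of the separation $R$ of two walkers can therefore be written as

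$$\Delta=\Delta^0+\Delta^1,\qquad\|\Delta^0\|_p\le Cp\,(1+|R|^{\varepsilon/2}),\qquad\|\Delta^1\|_p\le C_b\,p,\tag{26}$$

where $\Delta^0$ is the change for an ordinary pair.

*For $\varepsilon=1$, every speed is attainable.* Suppose that the supremum $U_*$ of attainable speeds is finite, and take an attainable $U\ge U_*/2$. Constants marked with an asterisk may depend on $U_*$, but not on $b$ or on the angle $\varphi$ below.

Steer two walkers from the origin for $M$ steps, independently given $v$, in the directions $e\cos\varphi\pm e'\sin\varphi$ with $e'\perp e$. Then $R_j-2jUe'\sin\varphi$ is a martingale. Burkholder's inequality and (26) bound $z=\max_{j\le M}\|R_j\|_4$ by $2UM+C\sqrt M(\sqrt z+C_b)$. Hence $z\le C_*M$ for large $M$.

By (7), (26) and the inequality $\min(x,1/\ell)\ge x-\ell x^2$, the conditional variance of $e\cdot\Delta$ is at least $c|R|-C\ell|R|^2-C_b$. Moreover $\mathrm E|R_j|\ge2jU\sin\varphi$. For $M$ large and $\ell\le M^{-2}$, summation gives $\mathrm E(e\cdot R_M)^2\ge c_*\varphi M^2$. Therefore

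$$\mathrm E|e\cdot R_M|\ge\|e\cdot R_M\|_2^3\,/\,\|e\cdot R_M\|_4^2\ge c_*\varphi^{3/2}M.$$

Keep the walker that is ahead along $e$. Since $\gamma=1$, this is a rule at the scale $M\ell$, with weight $2b^M$ and speed $U\cos\varphi+c_*\varphi^{3/2}/2$. For small $\varphi$ and $U$ close to $U_*$, this speed exceeds $U_*$, a contradiction.

### C. Contact between clouds

Fix an attainable speed $U$ with weight $b$, taking $U$ large if $\varepsilon=1$. Let $r=N\ell$, with $N$ large compared with constants depending on $U$ and $b$. Put

$$t=\lceil9N/U\rceil,\qquad\beta=c_1UN^{-\varepsilon},$$

where $c_1$ is small and independent of $U$ and $b$.

Start two walkers at distance at most $N$. While $|R|\ge A$, steer the first toward the second and let the second move as an ordinary particle. We have

$$|R+\Delta|-|R|\le\frac{R\cdot\Delta}{|R|}+\frac{|\Delta|^2}{2|R|}.$$

The mean change of $|R|$ is thus at most $-U+C|R|^{\varepsilon-1}+C_b/|R|\le-U/2$, for a suitable $A=A(U,b)$. For $|R|\le2N$, Eq. (26) gives $\|\Delta\|_p\le CpN^{\varepsilon/2}$. Expanding the exponential, we find

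$$\mathrm E\,e^{\beta(|R+\Delta|-|R|)}\le1-\beta U/2+C\beta^2N^\varepsilon\le e^{-\beta U/4}.$$

When $0<|R|<A$, use instead the optimal coupling of the ordinary kernels over a fixed number $J=J(A)$ of steps. By (25), the walkers then coincide with probability at least $3/4$. For any coupling, (8) and the triangle inequality bound the $L^p$ norm of the new separation $R'$ by $C_Jp$. Since $\beta\to0$ as $N\to\infty$, the Schwarz inequality gives $\mathrm E[e^{\beta|R'|+\beta UJ/4};R'\ne0]\le1$.

Thus $\mathbf 1_{R\ne0}\exp(\beta|R|+\beta Uj/4)$, with $j$ the elapsed time, is a supermartingale. Stop when $R=0$, $|R|>2N$, or $j\ge8N/U$; this happens by time $t$. The supermartingale starts at no more than $e^{\beta N}$. It ends at no less than $e^{2\beta N}$ if the walkers have not met, so this failure has probability at most $e^{-\beta N}$.

After stopping, let the walkers move as ordinary particles until time $t$, together if they have met. Backward induction over the steps bounds their laws, given $v$, by $b^tP_t(x,\cdot)$ and $b^tP_t(y,\cdot)$. By Markov's inequality, they meet with conditional probability at least $1/2$, except for velocities of probability $2e^{-\beta N}$. For all other velocities, $o_t(x,y)\ge b^{-t}/2$.

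Next start both walkers at $x$, and steer one of them along a fixed $e$. Stop the martingale $R_j-jUe$ when its length exceeds $N$; before that, $|R_j|\le11N$. By (26) and the exponential maximal inequality for each coordinate, the probability of stopping by time $t$ is at most

$$2d\exp\big(-\beta N/\sqrt d+C\beta^2N^\varepsilon t\big)\le2d\,e^{-c\beta N}.$$

Otherwise $|R_t|\ge8N$. Except for velocities of probability $4d\,e^{-c\beta N}$, this occurs with conditional probability at least $1/2$. For every ball of radius $N$, one of the walkers then lies outside it with conditional probability at least $1/4$. Hence $P_t(x,\cdot)$ has mass at least $b^{-t}/4$ outside every such ball.

Set $\omega_n=N^\gamma/t$, which is of order $UN^{1-\varepsilon}$, as is $\beta N$. It remains to arrange $b^{-t}/4\ge n^{-1/2}$ and $\omega_n\le\sqrt n$. For $\varepsilon<1$, take $b=2$, $U$ fixed and $N=c\ln n$. For $\varepsilon=1$, let $U$ and $N$ tend to infinity sufficiently slowly with $n$. This proves (22) and (23).

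## VI. Upper bounds for structure functions and density moments

Let $[r_-,r_+]$ be the range of $r$ in (22) and (23). Put $p=c_2\omega_n$ with $c_2$ small, and $h=p/n$. Define

$$L=\sup_{r_-\le r\le1}\sigma(r)/r^h,$$

which is finite for each $\nu_0$. We show that it is bounded independently of $\nu_0$.

Take $r\in[r_-,r_+]$, $|x-y|\le r$ and $t=r^\gamma/\omega_n$. Let $\pi$ be the optimal coupling of $P_t(x,\cdot)$ and $P_t(y,\cdot)$. It has mass $o=o_t(x,y)$ on the diagonal. Put

$$Z=\int(r+|x'-y'|)\,\pi(dx',dy').$$

Comparing both endpoints with a third particle released at $x$, and using (8), we obtain $\|Z\|_{2p}\le Cr$ and $\|Z\|_n\le C_nr$.

The function $\sigma$ is nondecreasing and subadditive, so $\sigma(r')\le L(r+r')^h+2r'\sigma(1)$ for all $r'$. The diagonal of $\pi$ does not contribute to $(\delta_x-\delta_y)P_t$. The inequalities of Minkowski and Hölder give

$$\mathcal N_T\big((\delta_x-\delta_y)P_t\big)\le L\,(1-o)^{1-h}Z^h+2\sigma(1)Z.$$

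By (22) and the Schwarz inequality,

$$\mathrm E\,(1-o)^{n-p}Z^p\le\big(e^{-\sqrt n}+e^{-c\omega_n}\big)^{1/2}(Cr)^p\le r^p/2,$$

provided $c_2$ is small and $n$ is large. Equation (11) now yields

$$\sigma(r)/r^h\le2^{-1/n}L+C_n[1+\sigma(1)].$$

For $r_+\le r\le1$ this holds trivially. Taking the supremum gives $L\le C_n[1+\sigma(1)]$. Since $\sigma(1)\le C\sqrt T$, this proves (5) for the tracer.

The argument applies unchanged at $T=\infty$ if $\sigma(1)$ is bounded. To verify this for $d\ge3$, assume $|\mathcal C(x)|\le C(1+|x|)^{-4}$. The regular radial solution of $\mathcal Mw=(1+r)^{-4}$ satisfies

$$w'(r)=\int_0^r\frac{ds}{(1+s)^4a_L(s)}\exp\Big[-(d-1)\int_s^r\frac{a_T(u)\,du}{a_L(u)\,u}\Big]\le\frac{C}{(1+r)^{3/2}},$$

because $a_T/a_L$ is bounded below and tends to $1$ at infinity, uniformly in $\nu_0$. Thus $w$ is bounded, and $\mathrm E\int_0^\infty|\mathcal C(R_s)|ds\le C$ for every initial separation. Every tail of the integral $\int_0^\infty|P_s(x,\cdot)|_{\mathcal C}^2ds$ therefore has conditional mean at most $C$. Time ordering bounds its $k$th moment by $k!\,C^k$, so $\sigma(1)\le C_n$.

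For the density, take $r_k=4^{-k}r_+$ and $t_k=r_k^\gamma/\omega_n$. Decrease $r_+$, if necessary, so that $\sum t_k\le T$. With $D$ as in (21), put $V_k=\min(1,r_k/D)^p$. We claim that over a time $t_k$, from any initial configuration and for $r_k\ge r_-$,

$$\mathrm E\,V_{k+1}(t_k)\le2^{-p/2}\,V_k(0).\tag{27}$$

Suppose first that $D\le r_k$ initially, so that $V_k(0)=1$. Given $v$, the particles are independent. Hölder's inequality and (23) give

$$\Pr(D_{t_k}\le r_k)\le\mathrm E\sup_zP_{t_k}(0,B(z,r_k))^{n-1}\le e^{-c\omega_n}+e^{-(n-1)/\sqrt n}.$$

Outside this event $V_{k+1}\le4^{-p}$, which proves (27) in this case.

Suppose next that $D>r_k$ initially. Apply (8), with exponent $2p$, to the pair that realizes $D$. For small $c_2$, its separation falls below $D/2$ with probability at most $(r_k/4D)^p$. Otherwise $V_{k+1}\le(r_k/2D)^p$. This again proves (27).

Place $k$ successive steps at the end of $[0,T]$. Then $\Pr(D_T\le r_k)\le2^{-pk/2}$ for all initial positions. Since the diffusion coefficients are bounded, this probability is also at most $C\exp(-c\max_i|x_i|^2)$. Integrating the geometric mean of the two bounds gives $\Phi(r_k,T)\le C_nr_k^{p/8}$. Together with (21), this completes the proof of (5), with $p_n=p/8$.

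## VII. Conclusion

We have shown that the anomalous exponents of the rapid-change model saturate for $\varepsilon>1$, including the Kolmogorov value $4/3$, and are unbounded for $\varepsilon\le1$. Below the threshold their order of growth is $(\ln n)^{1-\varepsilon}$. The threshold and the power of the logarithm do not depend on the dimension, the compressibility or the forcing. In particular, the dimensional law $\zeta_n=n(1-\varepsilon/2)$ fails at large $n$ for every $\varepsilon$. Since (5) holds in all directions, the lower bounds in (6) also apply to every anisotropic exponent $\zeta_{nl}$ of Ref. [7].

The two regimes differ in the occurrence of fronts at a finite time $T$. For $\varepsilon>1$, take $n\approx\ln(1/r)$ in (20) and use the bound $4\mathcal C(0)T$ on the conditional variance of an increment. It follows that, for some separation not exceeding $r$, a jump of order unity has probability at least $r^{C}$ as $\nu_0\to0$. For $\varepsilon\le1$, Eq. (5) makes this probability smaller than any power of $r$.

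These results agree with the saturation observed for smoother velocities [10]. They do not exclude a plateau in the limit $d\to\infty$ [9], because our constants depend on $d$. They do exclude growth proportional to $\ln n$ [11] at any fixed $\varepsilon>0$.

We have not determined the constants in (6), proved the existence of exact power laws, or found the precise growth at $\varepsilon=1$. For the steady state in $d=2$, the bound (5) remains conditional on the boundedness of $S_n(1)$.
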